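\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title[Transcendental shears]{An infinite lamination forces a transcendental shear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J81, 11J87, 57K20, 11J06}
\keywords{shear coordinates, geodesic laminations, Markov numbers, Hitchin representations, Subspace Theorem}

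\begin{abstract}
Every maximal geodesic lamination gives multiplicative shear coordinates on Teichm\"uller space. We determine when a hyperbolic surface with algebraic holonomy has algebraic coordinates: this happens if and only if the lamination has finitely many leaves. The same holds for Hitchin representations in every dimension. We also prove that no tangent line to Fock's function of the Markov numbers at an irrational point has both coefficients equal to logarithms of algebraic numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be the upper half-plane, and let $X=\Gamma\backslash\HH$ be a complete oriented hyperbolic surface of finite area. We call $X$ \textit{algebraic} if $\Gamma\subset \mathrm{PSL}_2(\R)$ can be chosen to consist of matrices with algebraic entries. A geodesic lamination $\lambda$ on $X$ is \textit{maximal} if its lift cuts $\HH$ into ideal triangles, which are called \textit{plaques}. The inscribed circle of a plaque touches each side at one point, the \textit{foot} of that side.

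Let $P$ and $Q$ be distinct plaques. Take the foot of the side of $P$ facing $Q$, and slide it along horocycles across the plaques separating $P$ from $Q$. It arrives on a side of $Q$, at a signed distance $\sigma(P,Q)$ from the foot of that side. We call $e^{\sigma(P,Q)}$ a \textit{multiplicative shear}. Thurston \cite{Thurston} and Bonahon \cite{Bonahon} showed that finitely many of these numbers determine the others and form global coordinates on Teichm\"uller space.

For an ideal triangulation, the multiplicative shears are cross-ratios, and they are algebraic exactly when $X$ is algebraic. For a general lamination, the holonomy is recovered from them only through infinite products. The problem is whether such a product can send an algebraic point to an algebraic point. We show that it never does.

\begin{theorem}\label{Theorem-shear}
Let $X$ be algebraic, and let $\lambda$ be a maximal geodesic lamination on $X$. Then all multiplicative shears of $X$ along $\lambda$ are algebraic if and only if $\lambda$ has finitely many leaves.
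\end{theorem}

Suppose next that $X$ is a once-punctured torus. McShane and Rivin \cite{McShaneRivin} proved that the lengths of simple closed geodesics extend to a norm on $H_1(X,\R)$, the \textit{stable norm}. It is differentiable in every irrational direction (see also \cite{SorrentinoVeselov}).

\begin{theorem}\label{Theorem-torus}
Let $X$ be an algebraic once-punctured torus, and let $\ell\in H^1(X,\R)$ be the derivative of the stable norm in an irrational direction. If $h_1,h_2$ is a basis of $H_1(X,\Z)$, then at least one of $e^{\ell(h_1)}$ and $e^{\ell(h_2)}$ is transcendental.
\end{theorem}

For instance, let $m_{p/q}$ be the Markov number with Farey index $p/q$. Fock \cite{Fock} showed that
\[
\psi(p/q)=\frac1q\operatorname{arcosh}\frac{3m_{p/q}}{2}
\]
extends to a continuous convex function. It is half the stable norm of the modular torus, restricted to a line. Hence, if $y=ax+b$ is tangent to the graph of $\psi$ at an irrational point, then $e^a$ or $e^b$ is transcendental.

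Let us describe the closest earlier results. The function $\psi$ records the growth of the Markov recursion, and $e^a,e^b$ play the role of B\"ottcher coordinates for it. In one variable, Becker and Bergweiler \cite{BeckerBergweiler} proved transcendence results for the values of such coordinates by Mahler's method. The leaves of a lamination of irrational slope on the torus are coded by Sturmian words. Allouche, Davison, Queff\'elec, and Zamboni \cite{ADQZ} proved that Sturmian continued fractions are transcendental, which concerns the endpoints of leaves rather than lengths. Luca, Ouaknine, and Worrell \cite{LOW} treated Sturmian expansions in an arbitrary algebraic base. Hare, Morris, Sidorov, and Theys \cite{HMST} obtained a constant $\alpha_*$ as the exponential of the slope of a function similar to $\psi$, and asked whether it is irrational. We do not answer their question, since our method needs all the coordinates at once. We know of no earlier work that poses or treats the problem solved by Theorem~\ref{Theorem-shear}.

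Our proof also works in higher rank. Suppose that $X$ is closed. A representation $\Gamma\to\mathrm{PSL}_n(\R)$ is \textit{Hitchin} if it can be deformed to the restriction of the irreducible representation $\mathrm{PSL}_2(\R)\to\mathrm{PSL}_n(\R)$. Extending the work of Fock and Goncharov \cite{FockGoncharov}, Bonahon and Dreyer \cite{BonahonDreyer} parametrized these representations by the logarithms of certain \textit{triple ratios} and \textit{double ratios} attached to $\lambda$. We recall them in Section~\ref{Section-Proof}. For $n=2$ they reduce to the multiplicative shears.

\begin{theorem}\label{Theorem-Hitchin}
Let $X$ be closed, and let $\lambda$ be a maximal geodesic lamination on $X$. Let $n\ge2$, and let $\rho\colon\Gamma\to\mathrm{PSL}_n(\R)$ be a Hitchin representation by matrices with algebraic entries. Then all triple ratios and double ratios of $\rho$ along $\lambda$ are algebraic if and only if $\lambda$ has finitely many leaves.
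\end{theorem}

No recurrence or Diophantine condition is imposed on $\lambda$. In particular, it need not be uniquely ergodic or invariant under a mapping class. All three theorems will be deduced from Proposition~\ref{Proposition-main}. They do not tell us which coordinate is transcendental, so the following remains open.

\begin{question}\label{Question-single}
In Theorem~\ref{Theorem-torus}, is $e^{\ell(h)}$ transcendental for every non-zero $h\in H_1(X,\Z)$?
\end{question}

\section{Strategy of the proof}\label{Section-Strategy}

Let $K\subset\R$ be a number field. We normalize its absolute values $|\cdot|_v$ so that the product formula holds and the given embedding yields the usual absolute value. We write
\[
\mathrm{h}(x)=\sum_v\log\max(1,|x|_v)
\]
for the height of $x\in K$. Let $S$ be a finite set of places containing the archimedean ones. Our only Diophantine tool is the following consequence of the Subspace Theorem, due to Evertse \cite[Theorem~2]{Evertse} (see also \cite[Section~6.2]{EvertseGyory}).

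\begin{theorem}\label{Theorem-Evertse}
For every $m\ge1$ and $\delta>0$, there exists $c=c(K,S,m,\delta)>0$ with the following property. If $x_0,\ldots,x_m$ are $S$-integers and no non-empty subsum of $x_0+\cdots+x_m$ vanishes, then
\[
|x_0+\cdots+x_m|\prod_{i=0}^m\prod_{v\in S}|x_i|_v\ \ge\ c\,\max_i|x_i|\,\exp\Bigl(-\delta\sum_{i=0}^m\mathrm{h}(x_i)\Bigr).
\]
\end{theorem}

The condition on subsums is automatic when we approximate from below by positive terms.

\begin{lemma}\label{Lemma-positive}
Let $0<\delta\le1$. Let $x$ be an $S$-integer, and let $u_1,\ldots,u_m$ be positive $S$-units with $u_1+\cdots+u_m<x$. Then
\[
x-(u_1+\cdots+u_m)\ \ge\ c\,\exp\Bigl(-3\mathrm{h}(x)-\delta\sum_{i=1}^m\mathrm{h}(u_i)\Bigr).
\]
\end{lemma}

\begin{proof}
A non-empty subsum of $x-u_1-\cdots-u_m$ is positive if it contains $x$, and negative otherwise. Thus Theorem~\ref{Theorem-Evertse} applies. It remains to use $\prod_{v\in S}|u_i|_v=1$, $\prod_{v\in S}|x|_v\le e^{\mathrm{h}(x)}$, and $|x|\ge e^{-\mathrm{h}(x)}$.
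\end{proof}

We illustrate the lemma with a classical theorem of Mahler \cite{Mahler}. The argument is the one used by Corvaja and Zannier \cite{CorvajaZannier} for lacunary series.

\begin{theorem}\label{Theorem-simple}
If $\alpha\in(0,1)$ is algebraic, then $\xi=\sum_{j\ge0}\alpha^{2^j}$ is transcendental.
\end{theorem}

\begin{proof}
Otherwise, choose $K$ and $S$ such that $\xi$ is an $S$-integer and $\alpha$ is an $S$-unit. The tail $x=\sum_{j\ge r}\alpha^{2^j}$ is an $S$-integer with $\mathrm{h}(x)\le C2^r$, where $C$ is independent of $r$. It exceeds the sum of its first $m$ terms by $O(\alpha^{2^{r+m}})$. This contradicts Lemma~\ref{Lemma-positive} if we take $m$ large, then $\delta$ small, and then let $r\to\infty$.
\end{proof}

In our situation, the role of $x$ is played by the trace of a closed curve which follows a leaf for a length $\tau$ and closes up along a short transverse arc. Two estimates will be in conflict:
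\begin{itemize}
\item if the holonomy is algebraic, then this trace is an $S$-integer of height $O(\tau)$;
\item if the shears are algebraic, then this trace is an infinite sum of positive $S$-units, and boundedly many of them approximate it to within any prescribed power of $e^{-\tau}$.
\end{itemize}
The bound on the number of terms comes from choosing the \textit{shortest} return to a small transverse arc. Minimality forces the gaps of the lamination on that arc to fall into boundedly many sequences, each decreasing by a factor of at least $e^{\tau}$ at every step. This is why no hypothesis on $\lambda$ is needed.

\section{Lemmas and auxiliary results}\label{Section-Lemmas}

We call a geodesic lamination \textit{irrational} if it is compact and minimal and is not a closed geodesic. We use the following standard facts; see \cite[Chapter~4]{CEG}, \cite{BirmanSeries}, \cite{Thurston}, and \cite[Section~2]{Bonahon}.
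\begin{enumerate}
\item[(L1)] Every geodesic lamination on $X$ with infinitely many leaves contains an irrational lamination.
\item[(L2)] An irrational lamination $\mu$ has no closed or isolated leaf. Each half-leaf is dense in $\mu$, and $\mu$ meets each transverse arc in a set of length zero.
\item[(L3)] The complement of $\mu$ has finitely many \textit{spikes}, that is, ends bounded by two asymptotic half-leaves. The horocyclic arcs crossing the spikes extend across $\mu$ to a foliation orthogonal to $\mu$, with a Lipschitz tangent field. Sliding along this foliation preserves distances on the leaves of $\mu$.
\end{enumerate}
By (L2), a minimal set of the geodesic flow tangent to $\mu$ projects onto $\mu$. Thus every unit vector tangent to $\mu$ lies in this minimal set or in its opposite.

Fix an irrational lamination $\mu$. Choose an embedded arc $k\colon[0,L]\to X$ in a leaf of the horocyclic foliation, parametrized by length, with $L<1$, with endpoints on $\mu$, and such that
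\[
\Lambda=\{s\in[0,L]\colon k(s)\in\mu\}
\]
is infinite. A component $d$ of $[0,L]\setminus\Lambda$ is called a \textit{gap}, and its length $\varepsilon(d)$ is its \textit{width}. Each gap crosses a spike.

Fix a lift $\tilde k$. Let $F(s)\in\mathrm{SL}_2(\R)$ be a continuous choice of matrix sending the unit vector at $i$ that points to the right to $\tilde k'(s)$. By (L3), $F$ is Lipschitz. For $s\in\Lambda$, the leaf through $\tilde k(s)$ is the geodesic $g_s$ from $F(s)0$ to $F(s)\infty$, and we orient it in this way. A gap $d=(s,t)$ has \textit{type} $+$ if its spike ends at $F(s)\infty$, and \textit{type} $-$ if it ends at $F(s)0$. In these two cases, respectively,
\begin{equation}\label{eq:unipotent}
F(s)^{-1}F(t)=\begin{pmatrix}1&\varepsilon(d)\\0&1\end{pmatrix},\qquad
F(s)^{-1}F(t)=\begin{pmatrix}1&0\\\varepsilon(d)&1\end{pmatrix}.
\end{equation}

A \textit{return} is a triple $(s,s',\gamma)\in\Lambda\times\Lambda\times\Gamma$ with $\gamma g_{s'}=g_s$ as oriented geodesics. For a return we have
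\begin{equation}\label{eq:return}
F(s)^{-1}\gamma F(s')=\pm a_r,\qquad a_r=\begin{pmatrix}e^{r/2}&0\\0&e^{-r/2}\end{pmatrix},
\end{equation}
where $|r|$ is the length of the corresponding leaf segment between $k(s)$ and $k(s')$. By (L3), $r$ depends only on $\gamma$. Returns can be inverted and composed in the obvious way.

Two gaps belong to the same \textit{class} if they cross the same spike of $X\setminus\mu$ and have the same type. Let $q$ be the number of classes. If $d=(s,t)$ and $d'=(s',t')$ belong to one class, then the two sides of the spike give returns $(s,s',\gamma)$ and $(t,t',\gamma)$ with the same $\gamma$, of length $|\log(\varepsilon(d)/\varepsilon(d'))|$. We say that $\gamma$ \textit{joins} $d$ and $d'$. We order each class by decreasing width.

\begin{lemma}\label{Lemma-classes}
There exist a finite set $\Gamma_0\subset\Gamma$ and $c_0>0$ such that any two consecutive gaps of a class are joined by an element of $\Gamma_0$, and the ratio of their widths is at least $e^{c_0}$.
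\end{lemma}

\begin{proof}
It suffices to consider an infinite class. A side of its spike crosses the interior of $k$ in the direction prescribed by the type. The tangent vectors to this side lie in a minimal set of the geodesic flow, so such crossings occur at bounded intervals. Each of them is an endpoint of a gap of the class. Hence the returns between consecutive gaps have bounded length. Since $\Gamma$ is discrete, only finitely many $\gamma$ occur. Therefore only finitely many ratios occur, and they all exceed $1$.
\end{proof}

Consequently, for every fixed $\nu>0$ and all $T\ge1$, we have
\begin{equation}\label{eq:count}
\#\{d\colon\varepsilon(d)\ge e^{-T}\}=O(T),\qquad
\sum_{\varepsilon(d)<e^{-T}}\varepsilon(d)^\nu=O(e^{-\nu T}).
\end{equation}

Let $n\ge2$, and let $\rho\colon\Gamma\to\mathrm{PSL}_n(\R)$ be a representation. We regard $\rho(\gamma)$ as a matrix defined up to sign. A map $G\colon\Lambda\to\mathrm{GL}_n(\R)$ is a \textit{positive framing} of $\rho$ if it satisfies the following conditions:
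\begin{enumerate}
\item[(F1)] $G$ is H\"older continuous, with some exponent $\nu>0$;
\item[(F2)] for every gap $d=(s,t)$ of type $+$ (resp.\ $-$), the matrix $E_d=G(s)^{-1}G(t)$ is unipotent upper (resp.\ lower) triangular, with positive entries above (resp.\ below) the diagonal;
\item[(F3)] for every return $(s,s',\gamma)$, the matrix $\Delta_\gamma=G(s)^{-1}\rho(\gamma)G(s')$ is diagonal and depends only on $\gamma$.
\end{enumerate}
By \eqref{eq:unipotent} and \eqref{eq:return}, for every $r\in\R$ the map $s\mapsto F(s)a_r$ is a positive framing of the inclusion $\Gamma\subset\mathrm{PSL}_2(\R)$. For this framing, the non-zero off-diagonal entry of $E_d$ is
\begin{equation}\label{eq:entries}
e^{-r}\varepsilon(d)\quad\text{if $d$ has type $+$},\qquad e^{r}\varepsilon(d)\quad\text{if $d$ has type $-$}.
\end{equation}

We set $N_d=E_d-I$, and we use the operator norm on matrices. By (F1), we have $\|N_d\|=O(\varepsilon(d)^\nu)$, and so $\sum_d\|N_d\|<\infty$. The next lemma is a form of the product formulas in \cite{Bonahon,BonahonDreyer}.

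\begin{lemma}\label{Lemma-product}
Let $G$ be a positive framing, and let $s'<s$ be points of $\Lambda$. Then
\begin{equation}\label{eq:product}
G(s')^{-1}G(s)=I+\sum_{j\ge1}\ \sum_{d_1<\cdots<d_j}N_{d_1}\cdots N_{d_j},
\end{equation}
where $d_1,\ldots,d_j$ run over the gaps in $(s',s)$, ordered from left to right. Moreover, $\det G$ is constant.
\end{lemma}

\begin{proof}
Delete from $[s',s]$ the gaps of width at least $e^{-T}$. By \eqref{eq:count} and (L2), there remain $O(T)$ intervals with endpoints in $\Lambda$, each of length $O(e^{-T})$. Thus $G(s')^{-1}G(s)$ is the ordered product of the matrices $E_d$ of the deleted gaps, interleaved with $O(T)$ matrices of the form $I+O(e^{-\nu T})$. Since $\prod_d(1+\|N_d\|)<\infty$, omitting the latter matrices changes the product by $O(Te^{-\nu T})$. We let $T\to\infty$. Expanding the product gives \eqref{eq:product}, and $\det E_d=1$ gives the last assertion.
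\end{proof}

\begin{lemma}\label{Lemma-shortest}
There exist arbitrarily large $\tau$ for which we can find two gaps of one class, with left endpoints $s'<s$ and with widths in the ratio $e^{\tau}$, such that:
\begin{enumerate}
\item[\textup{(i)}] the widths of two distinct gaps of one class in $(s',s)$ differ by a factor of at least $e^\tau$;
\item[\textup{(ii)}] the interval $(s',s)$ contains infinitely many gaps, and both types occur among them.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s_0\in\Lambda\cap(0,L)$, and let $J$ be a small open interval around $s_0$. By (L2), $J$ contains infinitely many gaps. Among all pairs of distinct gaps in $J$ that belong to a common class, choose one for which the ratio $e^\tau>1$ of the widths is the smallest. The minimum exists by Lemma~\ref{Lemma-classes}, because each such ratio is a product of numbers from a fixed finite subset of $(1,\infty)$. Then (i) holds by minimality.

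If $\tau$ stayed bounded as $J$ shrinks to $s_0$, then the corresponding leaf segments, whose lengths are at least $c_0$, would accumulate on a closed leaf through $k(s_0)$. Hence $\tau\to\infty$.

By (L2), there are infinitely many gaps between any two distinct gaps. Assume that all gaps in $(s',s)$ have the same type. Lemma~\ref{Lemma-product} for the framing $F$ shows that $H=F(s')^{-1}F(s)$ is unipotent triangular. Let $(s,s',\gamma)$ be the return joining our two gaps. By \eqref{eq:return},
\[
\gamma=\pm F(s')\,Ha_{\pm\tau}\,F(s')^{-1}.
\]
Thus $\gamma$ is hyperbolic and fixes an endpoint of $g_{s'}$. Therefore a half-leaf of $\mu$ spirals onto a closed geodesic, which must be a leaf of $\mu$. This contradicts (L2), and we obtain (ii).
\end{proof}

\section{Proofs of Theorems~\ref{Theorem-shear}--\ref{Theorem-Hitchin}}\label{Section-Proof}

\begin{proposition}\label{Proposition-main}
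Let $\mu$ and $k$ be as in Section~\ref{Section-Lemmas}. Let $\rho\colon\Gamma\to\mathrm{PSL}_n(\R)$ be a representation by matrices with algebraic entries, and let $G$ be a positive framing of $\rho$. Then some $E_d$ has a transcendental entry.
\end{proposition}

\begin{proof}
Assume that all entries of all $E_d$ are algebraic. Let $\gamma$ join two gaps $d$ and $d'$ of one class. Applying (F3) to both pairs of endpoints, we obtain
\begin{equation}\label{eq:conjugate}
E_{d'}=\Delta_\gamma^{-1}E_d\Delta_\gamma.
\end{equation}
By (F2), the ratios of the diagonal entries of $\Delta_\gamma$ are positive and algebraic. By Lemma~\ref{Lemma-product}, $\det\Delta_\gamma=\pm1$. Hence, after a choice of sign, the diagonal entries of $\Delta_\gamma$ are positive algebraic numbers. We always make this choice. Then the matrices $\Delta_\gamma$ multiply when the returns are composed.

Let $K\subset\R$ be the number field generated by the entries of the following finitely many matrices: the images of generators of $\Gamma$, the matrix $E_d$ for the first gap of each class, and the matrices $\Delta_\gamma$ for consecutive gaps. Choose $S$ so that the entries of the first kind are $S$-integers and all other non-zero entries are $S$-units. A gap of width at least $e^{-T}$ has at most $T/c_0$ predecessors in its class. Therefore, by \eqref{eq:conjugate},
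\begin{equation}\label{eq:height-E}
\text{the non-zero entries of $E_d$ are positive $S$-units of height $O(1+|\log\varepsilon(d)|)$.}
\end{equation}

Take $\tau\ge1$ and $s'<s$ as in Lemma~\ref{Lemma-shortest}, and let $(s,s',\gamma)$ be the return joining the two gaps. It is composed of at most $\tau/c_0$ returns between consecutive gaps. Hence there is a constant $C$, independent of $\tau$, with the following properties. The number $x=|\tr\rho(\gamma)|$ is an $S$-integer with
\begin{equation}\label{eq:height-x}
\mathrm{h}(x)\le C\tau,
\end{equation}
and the diagonal entries of $\Delta=\Delta_\gamma$ are positive $S$-units of height at most $C\tau$. In particular, $\|\Delta\|\le e^{C\tau}$. Put $H=G(s')^{-1}G(s)$. Its entries are non-negative by \eqref{eq:product}, so (F3) gives
\[
x=\tr(H\Delta).
\]

Fix an integer $M$ with $\nu M>4C+1$. We call a gap in $(s',s)$ \textit{wide} if its width is at least $e^{-M\tau}$, and \textit{narrow} otherwise. All widths are less than $1$. Thus, by Lemma~\ref{Lemma-shortest}(i), there are at most $q(M+1)$ wide gaps. Let $H_0$ be the ordered product of their matrices $E_d$. Expanding the trace in terms of entries and using \eqref{eq:height-E}, we obtain
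\[
\tr(H_0\Delta)=u_1+\cdots+u_m,\qquad m\le n^{q(M+1)+1},\qquad\sum_{i=1}^m\mathrm{h}(u_i)\le C'\tau,
\]
where the $u_i$ are positive $S$-units and $C'\ge1$ is independent of $\tau$.

The difference $H-H_0$ is the sum of those terms in \eqref{eq:product} that involve a narrow gap. All of these terms are non-negative matrices. By Lemma~\ref{Lemma-shortest}(ii), we can find gaps $d_1<d_2$ in $(s',s)$ of opposite types, at least one of which is narrow. By (F2), we have $\tr(N_{d_1}N_{d_2}\Delta)>0$. Together with \eqref{eq:count}, this yields
\begin{equation}\label{eq:upper}
0<x-\sum_{i=1}^mu_i\le n\|\Delta\|\Bigl(\sum_{d\text{ narrow}}\|N_d\|\Bigr)\prod_d(1+\|N_d\|)=O\bigl(e^{(C-\nu M)\tau}\bigr).
\end{equation}
On the other hand, \eqref{eq:height-x} and Lemma~\ref{Lemma-positive} with $\delta=1/C'$ give
\begin{equation}\label{eq:lower}
x-\sum_{i=1}^mu_i\ge c\,e^{-(3C+1)\tau}.
\end{equation}
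Here $c>0$ can be chosen independently of $\tau$, since $m$ is bounded. As $\nu M>4C+1$, the estimates \eqref{eq:upper} and \eqref{eq:lower} are incompatible for large $\tau$.
\end{proof}

We need two observations on a maximal lamination $\lambda$.

First, suppose that $\lambda$ has finitely many leaves. Each end of a non-closed leaf spirals onto a closed leaf or goes into a cusp. Hence the endpoints of all lifted leaves are fixed points of elements of $\Gamma\setminus\{1\}$. Moreover, a segment between two plaques crosses finitely many lifts of closed leaves, and all leaves that it crosses near such a lift are asymptotic to that lift. Therefore, the facing sides of two plaques are connected by a \textit{finite chain} of separating leaves, in which consecutive members share an endpoint.

Second, suppose that $\lambda$ contains an irrational lamination $\mu$, and choose $k$ as in Section~\ref{Section-Lemmas}. Since $L<1$, every leaf of $\lambda$ that crosses a gap runs into the corresponding spike. There are finitely many plaques modulo $\Gamma$. Thus each lifted gap is divided among finitely many plaques, and all of them have a vertex at the end of that spike. We give these plaques the type of the gap.

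\begin{proof}[Proof of Theorem~\ref{Theorem-shear}]
We may assume that $\Gamma$ consists of matrices with algebraic entries. Suppose that $\lambda$ has finitely many leaves. Then the endpoints of the leaves are algebraic or $\infty$, and the feet are algebraic points of $\HH$. Sliding along a finite chain is a composition of parabolic maps with algebraic entries. Hence $|\sigma(P,Q)|$ is the distance between two algebraic points, and $e^{\sigma(P,Q)}$ is algebraic.

Suppose that $\lambda$ has infinitely many leaves, and take $\mu\subset\lambda$ by (L1). Let $P$ be a plaque crossed by $\tilde k$. We orient the two sides that are crossed in the same way as the leaves $g_s$. The arc meets both sides at the same signed distance $y(P)$ from their feet. The horocyclic arc between these feet has length $1$. Hence the length of $\tilde k\cap P$ is $e^{-y(P)}$ for type $+$, and $e^{y(P)}$ for type $-$. Sliding along horocycles preserves distances and follows $\tilde k$, so
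\[
\sigma(P,Q)=\pm(y(P)-y(Q))
\]
for any two such plaques. Fix one of them, say $P_0$, and put $r=-y(P_0)$. By \eqref{eq:entries}, for the framing $Fa_r$ the non-zero off-diagonal entry of each $E_d$ is a finite sum of numbers $e^{\pm(y(P)-y(P_0))}$. By Proposition~\ref{Proposition-main}, one of these numbers is transcendental.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem-torus}]
In this proof, $\|\cdot\|$ denotes the stable norm. By \cite{McShaneRivin}, $\|h\|$ is at most the length of any loop in the class $h$, with equality for simple closed geodesics. Let $\theta\in H_1(X,\R)$ span the given irrational direction. There is an oriented irrational lamination $\mu$ such that the homology directions of its long leaf segments, closed up by short arcs, tend to that of $\theta$. Its complement is a once-punctured bigon, with one forward spike and one backward spike. We choose $k$ so short that the orientations of all $g_s$ agree with that of $\mu$.

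Remove from $X$ the part of the bigon between its two spikes. What remains is a deformation retract of $X$, and it is filled by the horocyclic foliation. The signed distance between the leaves of this foliation defines a class $\ell_0\in H^1(X,\R)$. If a forward leaf segment with ends on $k$ is closed up along $k$ to a loop of class $h$, then its length is $\ell_0(h)$.\\

\noindent\textbf{Claim:} We have $\ell_0=\ell$.\\

Put $f=\|\cdot\|-\ell_0$, which is convex and positively homogeneous. The loops above satisfy $f(h)\le1$. Taking longer and longer segments, we get $f(\theta)\le0$.

Now consider the first returns to a short subarc of $k$ whose interior meets $\mu$. The corresponding loops are simple, and their classes are non-zero. By \eqref{eq:return} and \eqref{eq:product}, such a loop $\gamma$ of class $h$ satisfies $|\tr\gamma|\ge2\cosh(\ell_0(h)/2)$. Therefore $f(h)\ge0$. Every leaf segment with ends on the subarc is a concatenation of first returns, so $\theta$ lies in the cone spanned by these finitely many classes. Since $\theta$ is irrational, they occur on both sides of $\theta$. As the subarc shrinks, their lengths tend to infinity, and so their directions tend to that of $\theta$. By convexity, it follows that $f(\theta)=0$ and $f\ge0$. Thus $\ell_0$ supports the norm at $\theta$, which proves the claim.\\

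Assume that $e^{\ell(h)}$ is algebraic for all $h\in H_1(X,\Z)$. Two gaps of the same type cross the same spike, so the ratio of their widths is algebraic by the claim. Take gaps $d^+$ and $d^-$ of types $+$ and $-$. Together with segments of the two sides of the bigon, they form a loop around the puncture. Since $\ell_0$ vanishes on this loop, the two segments have the same length $\tau$, and $e^\tau$ is algebraic. The holonomy of the loop is parabolic, and up to sign its trace is
\[
\tr\left(a_\tau\begin{pmatrix}1&\varepsilon(d^+)\\0&1\end{pmatrix}a_{-\tau}\begin{pmatrix}1&0\\-\varepsilon(d^-)&1\end{pmatrix}\right)=2-e^\tau\varepsilon(d^+)\varepsilon(d^-).
\]
Hence $\varepsilon(d^+)\varepsilon(d^-)=4e^{-\tau}$ is algebraic. For $r=\log\varepsilon(d^+)$, all the numbers in \eqref{eq:entries} are then algebraic. This contradicts Proposition~\ref{Proposition-main}.
\end{proof}

Before proving Theorem~\ref{Theorem-Hitchin}, we recall the coordinates of Bonahon and Dreyer. Let $\mathcal{F}^+$ and $\mathcal{F}^-$ be the complete flags in $\R^n$ fixed by the upper and the lower triangular matrices, respectively. By the \textit{line} of a flag we mean its one-dimensional subspace. We need the following facts from \cite{FockGoncharov}; see also \cite[Section~1]{BonahonDreyer}.
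\begin{enumerate}
\item[(T1)] A generic triple of flags is determined up to $\mathrm{PGL}_n(\R)$ by its triple ratios, and it has a representative $(\mathcal{F}^+,\mathcal{G},\mathcal{F}^-)$ defined over the field that they generate.
\item[(T2)] Suppose that $(\mathcal{F}^+,\mathcal{G},\mathcal{F}^-)$ has positive triple ratios and that the line of $\mathcal{G}$ contains a positive vector. Then the unipotent upper triangular matrix sending $\mathcal{F}^-$ to $\mathcal{G}$ has positive entries above the diagonal. The unipotent lower triangular matrix sending $\mathcal{F}^+$ to $\mathcal{G}$ has positive entries below the diagonal.
\item[(T3)] The double ratios of a generic quadruple of flags are projective invariants. If the lines of $\mathcal{G}'$ and $\mathcal{G}$ are spanned by $v$ and $w$, then the double ratios of $(\mathcal{F}^+,\mathcal{F}^-,\mathcal{G}',\mathcal{G})$ are $-v_{j+1}w_j/(v_jw_{j+1})$ for $1\le j<n$.
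\end{enumerate}

A Hitchin representation $\rho$ has an equivariant map $\xi$ from $\partial\HH$ to the space of flags, whose values at the fixed points of $\gamma\ne1$ are eigenflags of $\rho(\gamma)$. The eigenvalues of $\rho(\gamma)$ are real and distinct \cite{Labourie}. Bonahon and Dreyer \cite[Section~5]{BonahonDreyer} constructed \textit{slithering maps} $\Sigma_{gg'}\in\mathrm{SL}_n(\R)$, indexed by pairs of lifted leaves of $\lambda$, with the following properties.
\begin{enumerate}
\item[(S1)] We have $\Sigma_{gg}=I$ and $\Sigma_{g'g}=\Sigma_{gg'}^{-1}$. If one of $g,g',g''$ separates the other two, then $\Sigma_{gg''}=\Sigma_{gg'}\Sigma_{g'g''}$.
\item[(S2)] The map $\Sigma_{gg'}$ is locally H\"older continuous in each leaf, and $\Sigma_{\gamma g,\gamma g'}=\rho(\gamma)\Sigma_{gg'}\rho(\gamma)^{-1}$.
\item[(S3)] If $g$ and $g'$ are oriented in parallel, then $\Sigma_{gg'}$ sends the flags at the endpoints of $g'$ to those at the corresponding endpoints of $g$. It is unipotent if $g$ and $g'$ share an endpoint.
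\end{enumerate}
The triple ratios of $\rho$ along $\lambda$ are those of the flags at the three vertices of each plaque. Let $P$ and $Q$ be plaques with facing sides $g$ and $g'$, and with opposite vertices $z$ and $z'$. Their double ratios are those of
\[
\bigl(\xi(g^+),\ \xi(g^-),\ \xi(z),\ \Sigma_{gg'}\xi(z')\bigr),
\]
where $g^\pm$ are the endpoints of $g$. Reversing $g$ only inverts and permutes them. All these triple ratios and double ratios are positive \cite{FockGoncharov,BonahonDreyer}.

\begin{proof}[Proof of Theorem~\ref{Theorem-Hitchin}]
Suppose that $\lambda$ has finitely many leaves. Then the flags at the endpoints of the leaves are eigenflags, and so they are algebraic. For two leaves sharing an endpoint, (S3) determines the slithering map from these flags, and so it is algebraic. By (S1) applied along a finite chain, all the ratios are algebraic.

Suppose that $\lambda$ has infinitely many leaves, and assume that all the ratios are algebraic. Take $\mu\subset\lambda$ and $k$ as before. Fix a plaque $P$ crossed by $\tilde k$, and replace $k$ by a subarc of the same kind lying to the right of $P$. We orient all leaves crossing the original arc in the same way as the $g_s$. Let $g$ be the side of $P$ facing the new arc, and let $z$ be the opposite vertex. Choose $B\in\mathrm{GL}_n(\R)$ such that $B\mathcal{F}^\pm=\xi(g^\pm)$ and $B(1,-1,1,\ldots)^{\mathsf T}$ spans the line of $\xi(z)$. We define
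\[
G(s)=\Sigma_{g_sg}B\qquad(s\in\Lambda).
\]
Condition (F1) follows from (S2).

For a return $(s,s',\gamma)$, property (S2) gives
\[
G(s)^{-1}\rho(\gamma)G(s')=B^{-1}\,\Sigma_{gg_s}\Sigma_{g_s,\gamma g}\,\rho(\gamma)B.
\]
This matrix fixes $\mathcal{F}^+$ and $\mathcal{F}^-$ by (S3), so it is diagonal. If $(t,t',\gamma)$ is another return, then $\Sigma_{gg_t}=\Sigma_{gg_s}\Sigma_{g_sg_t}$ and $\Sigma_{g_t,\gamma g}=\Sigma_{g_tg_s}\Sigma_{g_s,\gamma g}$ by (S1). Hence the matrix is unchanged, and (F3) holds.

Let $Q$ be a plaque crossed by $\tilde k$. Suppose that the arc enters through $g'$ and leaves through $g''$, and let $z'$ be the vertex opposite to $g'$. We set
\[
\mathcal{G}=B^{-1}\Sigma_{gg'}\xi(z'),\qquad
E_Q=(\Sigma_{g'g}B)^{-1}\,\Sigma_{g''g'}\,(\Sigma_{g'g}B).
\]
Let $w$ span the line of $\mathcal{G}$. By (T3), the double ratios of $P$ and $Q$ are the numbers $w_j/w_{j+1}$. Thus we may take $w$ positive and algebraic. The triple $(\mathcal{F}^+,\mathcal{G},\mathcal{F}^-)$ is projectively equivalent to the triple of $Q$. By (T1), $\mathcal{G}$ is the image of an algebraic flag under a diagonal matrix. Comparing the lines shows that this matrix is algebraic up to a scalar. Hence $\mathcal{G}$ is algebraic.

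By (S3), $E_Q$ is unipotent. If $Q$ has type $+$, then $E_Q$ fixes $\mathcal{F}^+$ and sends $\mathcal{F}^-$ to $\mathcal{G}$. If $Q$ has type $-$, then $E_Q$ fixes $\mathcal{F}^-$ and sends $\mathcal{F}^+$ to $\mathcal{G}$. Therefore $E_Q$ has algebraic entries, and by (T2) it has the form required in (F2). Finally, by (S1), each $E_d$ is the product of the finitely many matrices $E_Q$ for the plaques dividing $d$, and these plaques have the same type. Thus $G$ is a positive framing for which every $E_d$ is algebraic. This contradicts Proposition~\ref{Proposition-main}.
\end{proof}

\section{Further discussions}\label{Section-Further}

Theorem~\ref{Theorem-torus} answers Question~\ref{Question-single} up to one possible exception.

\begin{corollary}\label{Corollary-one}
Let $X$ and $\ell$ be as in Theorem~\ref{Theorem-torus}. Then $e^{\ell([\gamma])}$ is transcendental for every simple closed geodesic $\gamma$ on $X$, with at most one exception up to orientation.
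\end{corollary}

\begin{proof}
Two distinct unoriented simple closed geodesics have linearly independent homology classes. If both were exceptions, then $e^{\ell(h)}$ would be algebraic for every $h\in H_1(X,\Q)$, contrary to Theorem~\ref{Theorem-torus}.
\end{proof}

\begin{remark}
We cannot remove the exception. If only one of $e^{\ell(h_1)}$ and $e^{\ell(h_2)}$ is algebraic, then the terms $u_i$ in \eqref{eq:upper} are no longer $S$-units, and Theorem~\ref{Theorem-Evertse} does not apply. The same obstacle arises for the constant $\alpha_*$ of \cite{HMST}.
\end{remark}

Bonahon \cite{Bonahon} also attached complex shear-bend coordinates to pleated surfaces with holonomy in $\mathrm{PSL}_2(\mathbb{C})$.

\begin{question}
Let a closed pleated surface have algebraic holonomy, and suppose that its maximal pleating lamination has infinitely many leaves. Must the exponential of one of its shear-bend coordinates be transcendental?
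\end{question}

Lemma~\ref{Lemma-shortest} does not depend on the representation. However, we used positivity to exclude vanishing subsums in Lemma~\ref{Lemma-positive} and to obtain the strict inequality in \eqref{eq:upper}. With complex coordinates, both steps would need another argument.

\end{document}
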